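\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{prop}[mydef]{Proposition}

\title{On the unbounded growth of Sobolev norms for a quasilinear wave equation on Schwarzschild--anti-de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

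\begin{document}
\maketitle

\begin{abstract}
We consider the conformally coupled complex scalar field with a Skyrme term
\[
\Box_g\phi+2\phi=i\nabla_\mu\big(Q^{\mu\nu}(\phi)\nabla_\nu\phi\big),
\qquad Q_{\mu\nu}(\phi)=\Im(\partial_\mu\overline{\phi}\,\partial_\nu\phi),
\]
on a Schwarzschild--anti-de Sitter black hole, with Dirichlet conditions at infinity. Linear waves decay only logarithmically on this spacetime, and this is expected to cause nonlinear instability. We show that for every mass of the black hole and every integer $s\geq6$, there are global solutions which are initially arbitrarily small in $H^s$, tend to zero in $H^{s-1}$, and are unbounded in $H^s$. Along a sequence of times, the $H^s$ norm exceeds $\exp(t^{1-o(1)})$. The growth comes from light rays which are accelerated along the homoclinic loop of the photon sphere, and it requires no resonance between the frequencies of the black hole.
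\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

This paper concerns the quasilinear wave equation
\begin{equation}\label{eq:main}
\begin{cases}
\Box_g\phi+2\phi=i\nabla_\mu\big(Q^{\mu\nu}(\phi)\nabla_\nu\phi\big)\\
r\phi|_{r=\infty}=0
\end{cases},
\qquad Q_{\mu\nu}(\phi)=\Im(\partial_\mu\overline{\phi}\,\partial_\nu\phi),
\end{equation}
for a complex function $\phi$, where $g$ is the Schwarzschild--anti-de Sitter metric of mass $M>0$,
\[
g=-\Big(1+r^2-\frac{2M}{r}\Big)\mathrm{d}t^2+\Big(1+r^2-\frac{2M}{r}\Big)^{-1}\mathrm{d}r^2+r^2(\mathrm{d}\theta^2+\sin^2\theta\dd\varphi^2).
\]
It is the Euler--Lagrange equation of the Lagrangian
\[
\tfrac12\nabla^\mu\phi\nabla_\mu\overline{\phi}-|\phi|^2+\tfrac14Q_{\mu\nu}Q^{\mu\nu},
\]
whose quartic term is that of the Skyrme and Faddeev models, for a flat target.

On this spacetime, an open set of null geodesics bounces forever between infinity and the potential barrier at the photon sphere $r=3M$. Holzegel and Smulevici proved that linear waves decay logarithmically \cite{HS13} and that this rate is sharp \cite{HS14}; see also Gannot \cite{Gannot}. They conjectured in \cite{HS13} that anti-de Sitter black holes are dynamically unstable. On the other hand, Dias, Horowitz, Marolf and Santos \cite{DHMS} pointed out that the lack of exact resonances between the trapped modes could be a source of stability.

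Kehle and Moschidis \cite{KM} recently proved a form of this instability for a model equation. For a quasilinear cubic wave equation on Schwarzschild--anti-de Sitter, and for generic values of $M$, they obtain arbitrary inflation of higher Sobolev norms from small data. Two questions arise from their theorem. Is there an instability for \emph{every} mass? Can the norm of a \emph{single} global solution be unbounded, so that the cascade never ends? We answer both questions positively for equation \eqref{eq:main}.

\subsection{Main results}

Let $r_+$ be the radius of the horizon, and fix $r_0<r_+$ close to $r_+$. From now on, $t$ denotes a time function which is regular across the future horizon and equals the static time on a neighbourhood of $\{r\geq3M\}$ (see part \ref{sub:spacetime}). With the coordinate $z=1/r$, the region $\{r_0\leq r\leq\infty\}$ of a slice of constant $t$ is the compact manifold $\Sigma=[0,z_0]\times\Sph$, where $z_0=1/r_0$.

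\begin{mydef}
For an integer $n\geq1$, we set
\[
\|\phi(t)\|_{\cH^n}:=\sum_{j=0}^n\|\partial_t^j(r\phi)(t)\|_{H^{n-j}(\Sigma)}.
\]
A global solution of class $\cH^n$ is a solution of \eqref{eq:main} such that $\partial_t^j(r\phi)\in C([0,\infty),H^{n-j}(\Sigma))$ for $0\leq j\leq n$.
\end{mydef}

The $\cH^1$ norm is equivalent to the usual non-degenerate energy norm. The inner boundary $\{r=r_0\}$ is spacelike, so a small classical solution is determined by its Cauchy data.

\begin{thm}[Unbounded solutions for every mass]\label{thm:main}
Let $M>0$, let $s\geq6$ be an integer and let $\eta>0$. There exists a global solution $\phi$ of \eqref{eq:main}, of class $\cH^s$, such that
\[
\|\phi(0)\|_{\cH^s}\leq\eta,\qquad
\sup_{t\geq0}\|\phi(t)\|_{\cH^{s-1}}\leq\eta,\qquad
\lim_{t\to+\infty}\|\phi(t)\|_{\cH^{s-1}}=0,
\]
and such that, for a sequence $t_k\to+\infty$ and a constant $C=C(M)$,
\begin{equation}\label{eq:growth}
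\|\phi(t_k)\|_{\cH^s}\geq\exp\Big(t_k\,e^{-C\sqrt{\log t_k}}\Big).
\end{equation}
\end{thm}

The lower bound already holds for the norm restricted to $\{r>3M\}$. By the standard energy inequality, a solution which stays small in $\cH^{s-1}$ grows at most exponentially in $\cH^s$, so the power of $t_k$ in \eqref{eq:growth} cannot be increased. The proof also gives smooth global solutions whose $\cH^s$ norm goes from arbitrarily small to arbitrarily large values.

We use one structural property of \eqref{eq:main}: the nonlinearity vanishes on real functions, so real solutions of the linear equation solve \eqref{eq:main}. Our method does not cover the Einstein equations, nor a general quasilinear equation. The solutions that we construct are special, and we make no claim about generic data.

The main step is a statement about light rays, Proposition \ref{prop:rays} below. A real solution changes the metric seen by imaginary perturbations. We construct a small, smooth and decaying real solution for which this metric has the following property. At arbitrarily late times, there start rays whose frequency is multiplied by $\exp(T^{1-o(1)})$ before a time $T$, and which then fall into the black hole.

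To find these rays, we use the fact that a null geodesic leaving the photon sphere outwards is reflected at infinity and returns to the photon sphere. A ray close to this homoclinic loop can wait near the photon sphere for a time that we may choose. It can therefore cross the slowly decaying waves near infinity with a favourable phase at every turn. The gain per turn is tiny, but the lifetime of the waves is so long that the total gain is very large.

We then place a Gaussian beam on each ray. Since the ray ends inside the black hole, the beam can be switched off there without changing the equation in $\{r\geq r_0\}$. Solving backwards in time, we obtain a nonlinear solution which is \emph{exactly} the real solution once the beam has disappeared. The step can thus be repeated infinitely many times, although no long time stability estimate is available.

\subsection{Comparison with other equations}

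For the defocusing cubic Schrödinger equation on $\mathbb{T}^2$, arbitrarily large finite growth was proved by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Unbounded solutions were found on $\R\times\mathbb{T}^2$ by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}, and only recently on $\mathbb{T}^2$ \cite{Chen}. The difficulty in passing from finite to infinite growth is that each step leaves a remainder which disturbs the following ones. In our construction, the black hole absorbs this remainder.

On pure anti-de Sitter space, linear waves do not decay and their frequencies are fully resonant. We refer to Bizoń and Rostworowski \cite{BR} and to Moschidis \cite{Moschidis} for the resulting instability. On Minkowski space, in contrast, small solutions of the Faddeev model are global \cite{LLZ}. Its geodesic solutions, which correspond to our real solutions, have global stability properties \cite{LZZ}.

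The acceleration of a geodesic by well-timed homoclinic excursions is an idea of Mather. It was developed in \cite{BT,DLS,GT,GL}, and we implement it with a separatrix map in the spirit of \cite{Treschev}. Xue \cite{Xue} studied Arnold diffusion of geodesics for prescribed perturbations of the Schwarzschild and Kerr metrics. That accelerated rays produce growing linear waves is classical, see for instance \cite{PR,Sbierski}. Solutions on black hole spacetimes were constructed backwards from their final state in \cite{DHR}. Here the perturbation which accelerates the rays is itself a solution of the equation, built from quasimodes of the kind introduced in \cite{Gannot,HS14}.

Section \ref{sec:notation} fixes the setting and states the known results that we use. Section \ref{sec:rays} constructs the real solution and its rays, and Section \ref{sec:nonlinear} proves Theorem \ref{thm:main}. One integral is computed in the appendix.

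\section{Notation}\label{sec:notation}

\subsection{The compactified spacetime}\label{sub:spacetime}

Set $\bar g=z^2g$ and $f(z)=1+z^2-2Mz^3$. The function $f$ vanishes at $z_+=1/r_+$. It increases on $[0,z_c]$, where $z_c=1/(3M)$, and has a non-degenerate maximum at $z_c$. We write
\[
\Omega:=\sqrt{f(z_c)}=\Big(1+\frac1{27M^2}\Big)^{1/2}>1,
\qquad x:=\int_0^z\frac{\mathrm{d}z'}{f(z')}\quad(z<z_+).
\]
If $\mathsf v$ is the static time minus $x$, then
\begin{equation}\label{eq:metric}
\bar g=-f\dd\mathsf v^2-2\dd\mathsf v\dd z+\mathrm{d}\theta^2+\sin^2\theta\dd\varphi^2 .
\end{equation}

In order to solve equations backwards in time, we extend the spacetime artificially inside the black hole. Let $z_*=z_0+2$ and $\tS=[0,z_*]\times\Sph$. We modify $f$ smoothly for $z\geq z_0+1$ so that $f=1$ near $z_*$, and we define $\bar g$ by \eqref{eq:metric}. Fix $z_1\in(z_c,z_+)$ and a smooth function $\mathsf k(z)>0$ with $f\mathsf k<2$, equal to $1/f$ for $z\leq z_1$ and near $z_*$. We set
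\[
t:=\mathsf v+\int_0^z\mathsf k .
\]
Then $\bar g^{-1}(\mathrm{d}t,\mathrm{d}t)=-\mathsf k(2-f\mathsf k)<0$. The metric $\bar g$ is smooth on $\R\times\tS$ and independent of $t$, and $\partial_t$ is timelike near both boundaries. For $z\leq z_1$,
\[
\bar g=f(-\mathrm{d}t^2+\mathrm{d}x^2)+\mathrm{d}\theta^2+\sin^2\theta\dd\varphi^2 .
\]

In the rest of the paper, $\nabla$ and all contractions refer to $\bar g$. By conformal covariance, $\phi=zu$ solves \eqref{eq:main} if and only if $u|_{z=0}=0$ and $\cP(u)=0$ for $z\leq z_0$, where
\[
\cP(u):=Pu-iz\nabla_\mu\big(Q^{\mu\nu}(zu)\partial_\nu(zu)\big),\qquad P:=\Box_{\bar g}-2Mz .
\]
We use the same formulas on $\R\times\tS$, with Dirichlet conditions on both boundaries. We write
\[
\|u(t)\|_n:=\sum_{j=0}^n\|\partial_t^ju(t)\|_{H^{n-j}(\tS)},
\]
and $\|u(t)\|_{n,\Sigma}$ for the same norm on $\Sigma$.

If $\psi$ is real, then $\cP(\psi)=P\psi$. For real $v$, the linearized operator satisfies $\cP'(\psi)(iv)=iP_\psi v$, where, with $\Phi=z\psi$,
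\begin{equation}\label{eq:Ppsi}
P_\psi v=\nabla_\mu(G^{\mu\nu}\partial_\nu v)+Vv,\qquad
G^{\mu\nu}=\big(1+z^2\nabla^\lambda\Phi\nabla_\lambda\Phi\big)\bar g^{\mu\nu}-z^2\nabla^\mu\Phi\nabla^\nu\Phi ,
\end{equation}
and $V$ is a real potential which is smooth if $\psi$ is smooth. A \emph{ray} of $P_\psi$ is a null bicharacteristic of $G$, parametrized by $t$ and reflected at $z=0$. Since $G=\bar g^{-1}$ at $z=0$, a reflection only changes the sign of the momentum dual to $x$.

\subsection{Linear and local theory}

We need two global facts about linear waves.

\begin{prop}[Boundedness and decay \cite{Holzegel,HS13}]\label{prop:linear}
Let $z_0-z_+>0$ be small. Let $\psi$ be a smooth solution of $P\psi=0$ on $[0,\infty)\times\Sigma$ which vanishes at $z=0$. Then for all $n\geq1$ and $t\geq0$,
\[
\|\psi(t)\|_{n,\Sigma}\leq C_n\|\psi(0)\|_{n,\Sigma}.
\]
If $\psi$ involves finitely many spherical harmonics, then each norm $\|\psi(t)\|_{n,\Sigma}$ decays exponentially, at a rate which depends on $n$ and on these harmonics.
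\end{prop}

The references give these estimates up to the horizon, for an energy which is equivalent to the square of our first order norm by Hardy's inequality. As usual, the higher order bounds follow by commuting with $\partial_t$, the rotations and the red-shift vector field, and the red-shift estimate extends them slightly inside the horizon \cite{DR}. The decay of the higher norms follows by interpolation.

We also need the local theory of mixed problems. Since $\cP$ comes from a Lagrangian, it is a real $2\times2$ system
\[
\cP(u)=A^{\mu\nu}(u,\partial u)\partial_\mu\partial_\nu u+B(u,\partial u),
\]
with symmetric matrices $A^{\mu\nu}=A^{\nu\mu}=\bar g^{\mu\nu}\mathrm{Id}+O(|u|^2+|\partial u|^2)$. Choose a stationary timelike vector field which equals $\partial_t$ near the boundaries. The associated energy is coercive whenever $\|u\|_{C^1}\leq\eta_0$, for some $\eta_0>0$. The classical theory of second order hyperbolic systems (see for instance \cite{Koch}) then gives the following, in both directions of time.
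\begin{itemize}
\item Smooth compatible data and a smooth source give a smooth solution. It can be continued as long as $\|u\|_{C^1}\leq\eta_0$ and $\|u(t)\|_5$ stays bounded.
\item If $U$ is smooth with $\|U\|_{C^1}\leq\eta_0$, then for every smooth $v$ vanishing on the boundary,
\begin{equation}\label{eq:energy}
\|v(t)\|_n\leq Ce^{C|t-t'|}\Big(\|v(t')\|_n+\sup\|\cP'(U)v\|_{n-1}\Big).
\end{equation}
The supremum is over the times between $t$ and $t'$, and $C$ depends only on $n$ and on bounds for finitely many derivatives of $U$ at those times.
\end{itemize}

\section{Acceleration of rays by a decaying linear wave}\label{sec:rays}

Fix $x_0>0$ such that $z(x_0)<z_c$ and
\begin{equation}\label{eq:x0}
f<\Omega\quad\text{for }0\leq x\leq x_0 .
\end{equation}
We denote by $L$ the momentum dual to $\varphi$. This section is devoted to the following result.

\begin{prop}[Accelerated rays]\label{prop:rays}
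There exists $c_0=c_0(M)>0$ with the following property. Let $s\geq6$ and $\eta>0$. There is a smooth real function $\psi$ on $[0,\infty)\times\tS$, vanishing on the boundary, such that $P\psi=0$ for $z\leq z_0$ and
\[
\sup_{t\geq0}\|\psi(t)\|_s\leq\eta/2,\qquad\lim_{t\to+\infty}\|\psi(t)\|_n=0\quad\text{for all }n .
\]
Moreover, for arbitrarily large $\ell$, there are times $S<t^*<S'$ and a ray of $P_\psi$ on $[S,S']$, with finitely many reflections, all transversal, such that:
\begin{enumerate}
\item[(i)] $\ell\leq S\leq3\ell$ and $S'\leq T:=e^{c_0\ell}$;
\item[(ii)] at the times $S$ and $t^*$, the ray is at $x=x_0$, and the size of its covector is comparable to $L$, uniformly in $\ell$;
\item[(iii)] $L(S)=1$ and $L(t^*)\geq\exp\big(Te^{-3\sqrt\ell}\big)$;
\item[(iv)] at the time $S'$, the ray is at $z=z_0+\frac12$.
\end{enumerate}
\end{prop}

We construct $\psi$ in part \ref{sub:wave}. We describe one turn of a ray around the homoclinic loop in part \ref{sub:turn}, and we iterate in part \ref{sub:iteration}. We may assume that $\eta$ is small. Throughout, $o(1)$ refers to the limit $\ell\to+\infty$, and the constants $c,C$ do not depend on $\ell$.

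\subsection{Construction of the linear wave}\label{sub:wave}

Fix an integer $m$ such that
\[
\mu:=m(\Omega-1)\geq10 .
\]
The function $\sin^\ell\theta\,e^{i\ell\varphi}$ is a spherical harmonic of degree $\ell$. On this harmonic, and for $z\leq z_1$, the equation $Pu=0$ reads
\[
\partial_t^2u+A_\ell u=0,\qquad A_\ell:=-\partial_x^2+f\,\big(\ell(\ell+1)+2Mz\big).
\]
Let $q_0$ and $q_1$ be the positive multiples of $ye^{-y^2/2}$ and $(2y^3-3y)e^{-y^2/2}$ which have norm one in $L^2(0,\infty)$. They are the first two Dirichlet eigenfunctions of $-\partial_y^2+y^2$, with eigenvalues $3$ and $7$.

\begin{lem}\label{lem:modes}
Let $\ell'\in\{\ell,\ell+m\}$ and $\nu\in\{0,1\}$. Let $\omega^2$ be the $(\nu+1)$-th Dirichlet eigenvalue of $A_{\ell'}$ on $(0,x_0)$, and write the eigenfunction as $R(\sqrt\ell\,x)$, with $\|R\|_{L^2}=1$ and a suitable sign. Then
\[
\omega=\ell'+2\nu+2+o(1),\qquad\|R-q_\nu\|_{L^2}=o(1),\qquad|\partial_y^nR(y)|\leq C_ne^{-cy^2}.
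\]
\end{lem}

\begin{proof}
In the variable $y=\sqrt\ell\,x$, we have $\ell^{-1}(A_{\ell'}-\ell'(\ell'+1))=-\partial_y^2+V_\ell(y)$. On $[0,x_0]$, the function $f$ is increasing and $f=1+x^2+O(x^3)$. Hence $V_\ell\to y^2$ locally uniformly, $V_\ell\geq cy^2$, and $|\partial_y^nV_\ell|\leq C_n(1+y^2)$. The min-max principle bounds the first eigenvalues from above, and the lower bound on $V_\ell$ makes the eigenfunctions precompact in $L^2$. This gives the convergence of $R$, and $\omega^2=\ell'(\ell'+1)+\ell(4\nu+3+o(1))$. The Gaussian bound follows from Agmon's estimate, and then from the equation for the derivatives.
\end{proof}

Let $(\omega_j,R_j)$, $j=0,1,2$, be given by the lemma for
\[
(l_0,\nu_0)=(\ell,0),\qquad(l_1,\nu_1)=(\ell,1),\qquad(l_2,\nu_2)=(\ell+m,0).
\]
Set $a_0=1$, $a_1=\alpha$ and $a_2=1/4$. The number $\alpha>0$ depends only on $M$, and will be fixed in the proof of Lemma \ref{lem:step}. Let $\chi(x)$ be a smooth cutoff, equal to $1$ for $x\leq x_0/2$ and to $0$ for $x\geq3x_0/4$. We define
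\[
\Psi_\ell:=\delta\,\chi(x)\Re\sum_{j=0}^2a_jR_j(\sqrt\ell\,x)\sin^{l_j}\theta\;e^{i(l_j\varphi-\omega_jt)},\qquad\delta:=e^{-\sqrt\ell}.
\]
The function $P\Psi_\ell$ is supported in $\{x_0/2\leq x\leq x_0\}$. By Lemma \ref{lem:modes}, there is $c_0>0$ such that $\|P\Psi_\ell(t)\|_n\leq C_ne^{-3c_0\ell}$ for all $t$ and $n$. We set $T=e^{c_0\ell}$.

Let $\psi_\ell$ solve $P\psi_\ell=0$ on $[0,\infty)\times\Sigma$, with the Cauchy data of $\Psi_\ell$ at $t=0$. It is smooth, because $\Psi_\ell$ is an exact solution near the boundary. We extend $\psi_\ell$ to $\tS$ with a fixed Seeley extension operator in the variable $z$, localized near $z=z_0$. Proposition \ref{prop:linear} and Duhamel's formula give
\[
\sup_{t\geq0}\|\psi_\ell(t)\|_n\leq C_n\ell^n\delta,\qquad
\sup_{0\leq t\leq2T}\|(\psi_\ell-\Psi_\ell)(t)\|_n\leq C_ne^{-c_0\ell}.
\]
For fixed $\ell$, all the norms of $\psi_\ell(t)$ decay exponentially.

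We can therefore choose inductively an increasing sequence $(\ell_j)_{j\geq1}$, with $\ell_0=1$, such that
\[
\sup_{t\geq0}\|\psi_{\ell_j}(t)\|_{s+j}\leq2^{-j-1}\eta\exp(-\ell_{j-1}^{3/4}),\qquad
\sup_{t\geq\ell_j}\ \sum_{1\leq i<j}\|\psi_{\ell_i}(t)\|_6\leq\exp(-\ell_j^{3/4}).
\]
The sum $\psi:=\sum_{j\geq1}\psi_{\ell_j}$ has the properties listed in the first part of Proposition \ref{prop:rays}. From now on, $\ell$ is a large term of the sequence. By the Sobolev embedding,
\begin{equation}\label{eq:close}
\|\psi-\Psi_\ell\|_{C^4([\ell,2T]\times\tS)}\leq C\exp(-\ell^{3/4}).
\end{equation}

\subsection{One turn around the homoclinic loop}\label{sub:turn}

\paragraph{The reduced system.}
The function $\psi$ is invariant under $\theta\mapsto\pi-\theta$, so we may restrict to rays in the equatorial plane. For $z\leq z_1$, we write their covectors as $L(-h\dd t+p\dd x+\mathrm{d}\varphi)$ with $L>0$. Solving the characteristic equation for $h>0$ gives a function $h(t,x,\varphi,p)$. The rays are the orbits of the Hamiltonian $Lh$, so that
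\begin{equation}\label{eq:reduced}
\dot x=\partial_ph,\qquad\dot p=-\partial_xh+p\,\partial_\varphi h,\qquad\dot\varphi=h-p\,\partial_ph,
\end{equation}
and
\begin{equation}\label{eq:identities}
\frac{\mathrm{d}}{\mathrm{d}t}\log L=-\partial_\varphi h,\qquad
\frac{\mathrm{d}}{\mathrm{d}t}h=\partial_th+h\,\partial_\varphi h .
\end{equation}
For the \emph{free rays}, which are those of $P$, the function $h$ is $h_0=\sqrt{p^2+f}$.

The size of the perturbation will be measured by
\[
\eps:=c_*\ell^{-1/2}\delta^2,\qquad c_*:=\frac{\Omega(1-\Omega^{-1})^2}{2\sqrt{1-\Omega^{-2}}}.
\]
Note that $\log(1/\eps)\sim2\sqrt\ell$. Thus every power of $\ell$ is $\eps^{-o(1)}$, while $\exp(-\ell^{3/4})$ is smaller than every power of $\eps$.

By \eqref{eq:Ppsi}, the characteristic equation is
\[
\big(1+z^2\nabla^\lambda\Phi\nabla_\lambda\Phi\big)(h_0^2-h^2)=\frac{z^2}{f}\big(h\,\partial_t\Phi+p\,\partial_x\Phi+f\,\partial_\varphi\Phi\big)^2 .
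\]
Let $D=\partial_t+h_0^{-1}(p\,\partial_x+f\partial_\varphi)$ be the derivative along free rays. For $\ell\leq t\leq2T$ and bounded $p$, we deduce from \eqref{eq:close} that
\begin{equation}\label{eq:expansion}
h=h_0+h_1+h_2,\qquad h_1:=-\frac{h_0}{2f}\big(zD(z\Psi_\ell)\big)^2,
\end{equation}
with $\|h_1\|_{C^4}\leq\eps\ell^C$ and $\|h_2\|_{C^3}\leq\eps^2\ell^C$. Outside the region $\{x\leq3x_0/4\}$, we have the much stronger bound
\begin{equation}\label{eq:outside}
\|G-\bar g^{-1}\|_{C^3}\leq C\exp(-\ell^{3/4}).
\end{equation}

\paragraph{The free rays.}
The quantity
\[
\kappa:=\Omega-h_0
\]
is constant on free rays. The level $\kappa=0$ contains the loop which is homoclinic to the photon sphere. For small $\kappa>0$, a free ray turns back at the point $x_\kappa$ where $f=E^2$, with $E=\Omega-\kappa$. The time and the angle between two reflections are
\[
\tau(\kappa)=2\int_0^{x_\kappa}\frac{E\dd x}{\sqrt{E^2-f}},\qquad
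\vartheta(\kappa)=2\int_0^{x_\kappa}\frac{f\dd x}{\sqrt{E^2-f}}.
\]
For small $\kappa>0$, they satisfy
\begin{equation}\label{eq:period}
\vartheta'(\kappa)=(\Omega-\kappa)\tau'(\kappa),\qquad c\leq-\kappa\tau'(\kappa)\leq C .
\end{equation}
Indeed, if $J(E)=2\int_0^{x_\kappa}\sqrt{E^2-f}\dd x$, then $\tau=J'(E)$ and $\vartheta=EJ'(E)-J(E)$, which gives the identity. For the bounds, write $f=\Omega^2-\zeta^2$ and $E^2=\Omega^2-\zeta_0^2$. Since the maximum of $f$ is non-degenerate, $\mathrm{d}x=-\mathsf w(\zeta)\dd\zeta$ with $\mathsf w$ smooth and positive. Then
\[
\frac{\tau}{2E}=\int_{\zeta_0}^{\sqrt{\Omega^2-1}}\frac{\mathsf w(\zeta)\dd\zeta}{\sqrt{\zeta^2-\zeta_0^2}},
\]
and the substitution $\zeta=\zeta_0\cosh\sigma$ shows that $\zeta_0\partial_{\zeta_0}$ of this integral tends to $-\mathsf w(0)$ as $\zeta_0\to0$.

We use the two sections
\[
\Pi^-=\{x=x_0,\ p<0\},\qquad\Pi^+=\{x=x_0,\ p>0\}.
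\]
A point of $\Pi^-$ is labelled by $(t,\varphi,\kappa)$, where $t$ and $\varphi$ are the time and the angle of the next reflection of the free ray through this point. On $\Pi^+$, we use the previous reflection. With these coordinates, the free passage from $\Pi^-$ to $\Pi^+$ is the identity. In the rest of this section, the label $t$ ranges over $[3\ell/2,T]$.

\paragraph{The passage near the boundary.}
Define the Melnikov function
\[
\cM(t,\varphi,\kappa):=-\int h_1,
\]
where the integral is taken in time along the free ray with label $(t,\varphi,\kappa)$, from $\Pi^-$ to $\Pi^+$. We introduce the phases
\[
\theta_1=(\omega_1-\omega_0)t,\qquad\theta_2=m\varphi-(\omega_2-\omega_0)t .
\]
By Lemma \ref{lem:modes}, $\omega_1-\omega_0=2+o(1)$ and $\omega_2-\omega_0=m+o(1)$. The following expansion is proved in Section \ref{sec:appendix}.

\begin{lem}\label{lem:melnikov}
Let $a=2\alpha\int_0^\infty y^4q_0q_1\dd y$ and $b=\frac12\int_0^\infty y^4q_0^2\dd y$. Then $a,b>0$, and for some constant $d$,
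\[
\eps^{-1}\cM(t,\varphi,0)=d+a\cos\theta_1+b\cos\theta_2+\frac a4\cos(\theta_1+\theta_2)+o(1),
\]
where the remainder tends to zero uniformly on $\R^2$, with its derivatives of order at most two.
\end{lem}

Up to $o(1)$ in $C^1$, applying $\partial_t+\Omega\partial_\varphi$ and $\partial_\varphi$ to this expression gives respectively
\begin{align*}
F&:=-2a\sin\theta_1-\mu b\sin\theta_2-(\mu+2)\frac a4\sin(\theta_1+\theta_2),\\
\Gamma&:=-mb\sin\theta_2-m\frac a4\sin(\theta_1+\theta_2).
\end{align*}
These two functions are related by
\begin{equation}\label{eq:FGamma}
\frac\mu m\Gamma=F+2a\sin\theta_1+\frac a2\sin(\theta_1+\theta_2).
\end{equation}

\begin{lem}\label{lem:boundary}
For $|\kappa|\leq\eps$, the ray issued from $(t,\varphi,\kappa)\in\Pi^-$ is reflected once, transversally, and reaches $\Pi^+$ at a point $(t^+,\varphi^+,\kappa^+)$. We have $(t^+,\varphi^+)=(t,\varphi)+o(1)$ in $C^1$, and
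\[
\kappa^+=\kappa+\eps(F+\varrho),\qquad
|\varrho|+|\partial_t\varrho|+|\partial_\varphi\varrho|=o(1),\qquad|\partial_\kappa\varrho|\leq\ell^C .
\]
During this passage, $\log L$ changes by $\eps(\Gamma+o(1))$.
\end{lem}

\begin{proof}
The free ray crosses $\{x=x_0\}$ and $\{x=0\}$ transversally, and the passage takes a bounded time. We apply Gronwall's lemma to \eqref{eq:reduced} and to its linearization, on the incoming and on the outgoing part, using $x$ as the parameter. By \eqref{eq:expansion}, the ray differs from the free ray by $O(\eps\ell^C)$, in $C^1$ with respect to $(t,\varphi,\kappa)$. This proves the first assertions.

Next we integrate \eqref{eq:identities}. On the sections, $h=\Omega-\kappa$ up to the negligible error given by \eqref{eq:outside}. The derivatives $\partial_th$ and $\partial_\varphi h$ only involve $h_1+h_2$. Dropping $h_2$, replacing the factor $h$ by $\Omega-\kappa$, and replacing the ray by the free ray produce errors $O(\eps^2\ell^C)$ in $C^1$. Since free rays are invariant under translations in $t$ and $\varphi$, we obtain
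\[
\kappa^+-\kappa=\big(\partial_t+(\Omega-\kappa)\partial_\varphi\big)\cM+O_{C^1}(\eps^2\ell^C),
\]
and the change of $\log L$ is $\partial_\varphi\cM+O(\eps^2\ell^C)$. The derivatives of $\cM$ of order at most three are $O(\eps\ell^C)$. As $|\kappa|\leq\eps$, we may set $\kappa=0$ in these expressions and in their derivatives in $t$ and $\varphi$, with an error $O(\eps^2\ell^C)$. We conclude with Lemma \ref{lem:melnikov}.
\end{proof}

\paragraph{The passage near the photon sphere.}

\begin{lem}\label{lem:sphere}
Consider the ray issued from $(t^+,\varphi^+,\kappa^+)\in\Pi^+$.
\begin{itemize}
\item If $\eps^3\leq\kappa^+\leq\eps^2$, it reaches $\Pi^-$ within a time $C\sqrt\ell$, at the point
\[
(t',\varphi',\kappa')=\big(t^++\tau(\kappa^+),\ \varphi^++\vartheta(\kappa^+),\ \kappa^+\big)+O_{C^1}(\eps^{10}),
\]
and $\log L$ changes by $O(\eps^{10})$.
\item If $\kappa^+=-\eps^2$, it reaches $\{z=z_0+\frac12\}$ within a time $C\sqrt\ell$.
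\end{itemize}
\end{lem}

\begin{proof}
For free rays, the first statement holds with no error, and the time is $O(\log(1/\eps))$ by \eqref{eq:period}. A free ray with $E=\Omega+\eps^2$ passes the non-degenerate maximum of $f$ in a time $O(\log(1/\eps))$. In the coordinates \eqref{eq:metric}, its momentum dual to $z$ is $-L/(E+\sqrt{E^2-f})$, and it crosses $[z_1,z_0+\frac12]$ with $\mathrm{d}z/\mathrm{d}t$ bounded below.

In both cases, the free ray stays in a fixed compact subset of the reduced phase space for a time $O(\sqrt\ell)$, in the region where \eqref{eq:outside} holds. By Gronwall's lemma, the perturbed and free flows differ in $C^1$ by at most $\exp(C\sqrt\ell-\ell^{3/4})=O(\eps^{10})$. The same bound holds for $\log L$. The final crossings are uniformly transversal, and the lemma follows.
\end{proof}

\subsection{Iteration}\label{sub:iteration}

\begin{mydef}
An admissible curve is a $C^1$ curve $t\mapsto(t,\varphi(t),\kappa(t))$ in $\Pi^-$, defined on an interval of length $2\pi$, such that
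\[
|\kappa|\leq2\eps^2,\qquad
\Big|\frac{\mathrm{d}\kappa}{\mathrm{d}t}\Big|\leq\eps^{3/2},\qquad
\Big|\frac{\mathrm{d}\varphi}{\mathrm{d}t}-\Omega\Big|\leq\eps^{1/2}.
\]
\end{mydef}

\begin{lem}\label{lem:step}
If $\alpha$ is small enough, there is $c_1>0$ such that the following holds for large $\ell$. Every admissible curve with labels $t\in[2\ell,T/2]$ contains an arc such that:
\begin{enumerate}
\item[(a)] on this arc, $\kappa^+$ takes every value in $[-\eps^2,\eps^2]$, and $\log L$ increases by at least $c_1\eps$ between $\Pi^-$ and $\Pi^+$;
\item[(b)] the rays of the arc with $\eps^3\leq\kappa^+\leq\eps^2$ return to $\Pi^-$ along a curve which contains an admissible curve.
\end{enumerate}
\end{lem}

\begin{proof}
Along an admissible curve,
\[
\frac{\mathrm{d}\theta_1}{\mathrm{d}t}=2+o(1),\qquad\frac{\mathrm{d}\theta_2}{\mathrm{d}t}=\mu+o(1).
\]
There is therefore an interval of length $1$ on which $\sin\theta_1\geq1/2$. Since $\mu\geq10$, it contains an interval $I$ on which $\theta_2$ describes $[k\pi-\frac\pi4,k\pi+\frac\pi4]$ for some $k\in\Z$.

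On $I$, we have $F=-\mu b\sin\theta_2+O(a)$ in $C^1$, with a constant which depends only on $\mu$. We fix $\alpha$, hence $a$, so small that $|\mathrm{d}F/\mathrm{d}t|\geq\mu^2b/2$ on $I$, and that $F$ takes values of opposite signs and of modulus at least $\mu b/2$ at the two ends of $I$. By Lemma \ref{lem:boundary} and the bounds on $\kappa$,
\[
\kappa^+=\eps(F+o(1))\quad\text{in }C^1(I).
\]
Thus $|\mathrm{d}\kappa^+/\mathrm{d}t|\geq c\eps$ on $I$, and $\kappa^+$ maps a subinterval of $I$ onto $[-\eps^2,\eps^2]$. This subinterval defines our arc. On it we have $F=o(1)$, so \eqref{eq:FGamma} yields
\[
\frac\mu m\Gamma\geq a-\frac a2-o(1).
\]
Together with Lemma \ref{lem:boundary}, this proves (a).

For (b), we parametrize the arc by $\kappa^+\in[\eps^3,\eps^2]$. The derivatives of $t^+$ and $\varphi^+$ with respect to $\kappa^+$ are $O(\eps^{-1})$. By Lemma \ref{lem:sphere} and \eqref{eq:period},
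\[
\frac{\mathrm{d}t'}{\mathrm{d}\kappa^+}=\tau'(\kappa^+)+O(\eps^{-1}),\qquad
\frac{\mathrm{d}\varphi'}{\mathrm{d}\kappa^+}=(\Omega-\kappa^+)\tau'(\kappa^+)+O(\eps^{-1}),\qquad
\frac{\mathrm{d}\kappa'}{\mathrm{d}\kappa^+}=O(1),
\]
where $|\tau'(\kappa^+)|\geq c/\kappa^+\geq c\eps^{-2}$. The image is therefore a graph over $t'$, and
\[
|\kappa'|\leq2\eps^2,\qquad\frac{\mathrm{d}\kappa'}{\mathrm{d}t'}=O(\eps^2),\qquad\frac{\mathrm{d}\varphi'}{\mathrm{d}t'}=\Omega+O(\eps).
\]
The range of $t'$ has length at least $c\log(1/\eps)$, which exceeds $2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rays}]
We start from the admissible curve $\{(t,\Omega t,0)\mid2\ell\leq t\leq2\ell+2\pi\}$, and we apply Lemma \ref{lem:step} successively $N=\lfloor T/\ell\rfloor$ times. Each turn lasts at most $C\sqrt\ell$, so all the labels remain in $[2\ell,T/2]$. At the last application, we select the point of the arc where $\kappa^+=-\eps^2$.

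Each curve is contained in the image of the preceding arc. The selected point therefore belongs to a ray which starts on the first curve and visits all the arcs. Let $S$ be its starting time, and $t^*$ the time of its last crossing of $\Pi^+$. We normalize it by $L(S)=1$. Lemmas \ref{lem:sphere} and \ref{lem:step} give, for large $\ell$,
\[
\log L(t^*)\geq N\big(c_1\eps-C\eps^{10}\big)\geq c\,T\ell^{-3/2}e^{-2\sqrt\ell}\geq Te^{-3\sqrt\ell}.
\]
By the second part of Lemma \ref{lem:sphere}, the ray then reaches $\{z=z_0+\frac12\}$ at a time $S'\leq T$. Property (ii) holds because $h$ and $p$ are bounded on the sections.
\end{proof}

\section{Unbounded solutions of the nonlinear equation}\label{sec:nonlinear}

We now prove Theorem \ref{thm:main}. We fix $s\geq6$, and we may assume that $\eta$ is so small that $\sup_t\|u(t)\|_3\leq\eta$ implies $\|u\|_{C^1}\leq\eta_0/2$. Let $\psi$ be given by Proposition \ref{prop:rays}. We attach a linear wave to each ray in part \ref{sub:beams}, turn it into a nonlinear solution in part \ref{sub:approx}, and sum infinitely many such corrections in part \ref{sub:convergence}.

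\subsection{Gaussian beams}\label{sub:beams}

Fix one of the rays of Proposition \ref{prop:rays}. The large parameter is now a frequency $\xi$, and the constants in the symbols $O(\cdot)$ may depend on the ray.

We use the construction of Gaussian beams along a ray with transversal reflections \cite{Ralston}. It provides smooth functions $B_\xi$ on $[S,S']\times\tS$, vanishing on the boundary and supported in any prescribed neighbourhood of the ray, such that
\begin{equation}\label{eq:beam}
\sup_t\|B_\xi(t)\|_n=O(\xi^{n-1/2})\quad\text{for all }n\geq0,\qquad
\sup_t\|P_\psi B_\xi(t)\|_s=O(\xi^{-1}).
\end{equation}
Near the times $S$ and $t^*$, they have the form
\[
B_\xi=\xi^{1/4}e^{i\xi\Theta}\big(\beta_0+\xi^{-1}\beta_1+\dots+\xi^{-J}\beta_J\big).
\]
On the ray, $\beta_0\neq0$, the phase $\Theta$ is real, and $\mathrm{d}\Theta$ is the covector of the ray. On each slice, $\Im\Theta$ is comparable to the square of the distance to the ray.

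The next lemma expresses the fact that the energy of a beam follows the frequency of its ray (compare \cite{Sbierski}).

\begin{lem}\label{lem:beam}
One can multiply $B_\xi$ by a constant so that, for $t\in\{S,t^*\}$ and large $\xi$,
\[
C_1^{-1}\big(\xi L(t)\big)^{s-1/2}\leq\|\Re B_\xi(t)\|_s\leq C_1\big(\xi L(t)\big)^{s-1/2},
\]
where $C_1$ does not depend on the ray.
\end{lem}

\begin{proof}
The operator \eqref{eq:Ppsi} is in divergence form with real coefficients, and $B_\xi$ vanishes on the boundary. By \eqref{eq:beam}, the charge
\[
\Im\int_{\tS}\overline{B_\xi}\,G^{t\nu}\partial_\nu B_\xi\,\sin\theta\dd z\dd\theta\dd\varphi
\]
is constant in time up to $O(\xi^{-3/2})$. At $t\in\{S,t^*\}$, it is asymptotic to $\xi\,G^{t\nu}\partial_\nu\Theta\,\|B_\xi(t)\|_{L^2}^2$, where $G^{t\nu}\partial_\nu\Theta$ is evaluated on the ray. This factor is comparable to $L(t)$, uniformly over our rays. The charge has a nonzero limit as $\xi\to+\infty$, which we normalize to $1$. Then $\|B_\xi(t)\|_{L^2}^2$ is comparable to $(\xi L(t))^{-1}$ at both times.

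To leading order, each derivative multiplies $B_\xi$ by a component of $i\xi\dd\Theta$. By (ii), $\|B_\xi(t)\|_s$ is therefore comparable to $(\xi L(t))^{s-1/2}$. Finally, the spatial part of $\mathrm{d}\Theta$ does not vanish on the ray, so the terms containing $e^{2i\xi\Theta}$ have negligible integrals. Hence taking the real part divides the leading terms by $\sqrt2$.
\end{proof}

\subsection{Construction of approximate solutions}\label{sub:approx}

We first check that a high frequency perturbation of bounded $H^s$ norm evolves linearly on a fixed time interval.

\begin{lem}\label{lem:nonlinear}
Let $U$ be smooth on $[0,S']\times\tS$, vanishing on the boundary, with $\|U\|_{C^1}\leq\eta_0/2$. Let $Y_\xi$ be smooth functions which vanish for $t$ near $S'$, with
\[
\sup_t\|Y_\xi(t)\|_{n-1}=O(\xi^{n-s}),\qquad1\leq n\leq s+1 .
\]
For large $\xi$, there are smooth functions $w_\xi$ and $v_\xi$, vanishing on the boundary and for $t$ near $S'$, such that
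\[
\cP(U+w_\xi)=\cP(U)+Y_\xi,\qquad\cP'(U)v_\xi=Y_\xi .
\]
Moreover, as $\xi\to+\infty$,
\[
\sup_t\|w_\xi(t)\|_{s-1}\to0,\qquad\sup_t\|(w_\xi-v_\xi)(t)\|_s\to0 .
\]
\end{lem}

\begin{proof}
We solve both equations backwards from zero data at $t=S'$, where the compatibility conditions are trivially satisfied. The first equation has the form
\[
A^{\mu\nu}\big(U+w,\partial(U+w)\big)\partial_\mu\partial_\nu w=Y_\xi+\mathcal B(w,\partial w),
\]
where $\mathcal B$ is a polynomial with smooth coefficients and no constant term. As long as $\|U+w\|_{C^1}\leq\eta_0$, the energy inequality and the Sobolev product estimates give
\[
\|w(t)\|_n\leq C\sup_{t'}\|Y_\xi(t')\|_{n-1}=O(\xi^{n-s}),
\]
where $C$ depends only on $U$, $S'$, $n$ and a bound for $\|w\|_{\max(5,n-1)}$ on $[t,S']$.

For $n=5$, the right-hand side tends to zero because $s\geq6$. By a continuity argument, $w_\xi$ exists on $[0,S']$ for large $\xi$. By induction on $n$, we then get
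\begin{equation}\label{eq:wbounds}
\sup_t\|w_\xi(t)\|_n=O(\xi^{n-s}),\qquad1\leq n\leq s+1 .
\end{equation}

Now consider $\cP(U+w_\xi)-\cP(U)-\cP'(U)w_\xi$, and differentiate it at most $s-1$ times. We obtain terms which are quadratic in $w_\xi$ with at most $s+2$ derivatives in total, or cubic with at most $s+3$ derivatives in total. No factor carries more than $s+1$ derivatives. We estimate the factor of highest order in $L^2$ and the others in $L^\infty$, at the cost of two more derivatives each. By \eqref{eq:wbounds}, these terms are $O(\xi^{4-s})$ and $O(\xi^{7-2s})$ in $L^2$. Thus $\sup_t\|\cP'(U)(w_\xi-v_\xi)\|_{s-1}\to0$, and \eqref{eq:energy} ends the proof.
\end{proof}

\begin{mydef}
An eventually real solution is a smooth function $U$ on $[0,\infty)\times\tS$, vanishing on the boundary, such that $\cP(U)=0$ for $z\leq z_0$ and $U=\psi$ for all large $t$.
\end{mydef}

\begin{prop}[One step of the cascade]\label{prop:step}
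Let $U$ be an eventually real solution with $\sup_t\|U(t)\|_{s-1}\leq\eta$, and let $0<\gamma<1$ and $t_0>0$. There are times $t_0<S<t^*<S'$ and a function $w$, vanishing for $t\geq S'$, such that $U+w$ is an eventually real solution and
\[
\sup_{t\geq0}\|w(t)\|_{s-1}\leq\gamma,\qquad
\sup_{0\leq t\leq S}\|w(t)\|_s\leq\gamma,\qquad
\|w(t^*)\|_{s,\Sigma}\geq2\exp\Big(t^*e^{-C\sqrt{\log t^*}}\Big),
\]
where $C=3/\sqrt{c_0}$.
\end{prop}

\begin{proof}
After increasing $t_0$, we may assume that $U=\psi$ for $t\geq t_0$. All the derivatives of $U$ are bounded on $[0,\infty)\times\tS$. Hence \eqref{eq:energy} holds for $n=s$ with one constant $C_U$ at all times. We choose a ray from Proposition \ref{prop:rays}, with $\ell>t_0$ so large that, with $K:=\exp(Te^{-3\sqrt\ell})$,
\begin{equation}\label{eq:choice}
C_1C_Ue^{3C_U\ell}e^{-\ell^2}\leq\frac\gamma2,\qquad C_1^{-1}e^{-\ell^2}K^{s-1/2}\geq3K .
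\end{equation}
The ray is now fixed, and it remains to choose $\xi$.

By (iv), we can take the beams $B_\xi$ supported in $\{z>z_0\}$ for $t$ in some interval $[S'-\sigma,S']$, with $S'-\sigma>t^*$. We also take them supported in $\{z<z_c\}$ for $t$ near $t^*$. Let $\rho(t)$ be a smooth cutoff, equal to $1$ for $t\leq S'-\sigma$ and to $0$ near $S'$. We set
\[
Y_\xi:=ie^{-\ell^2}\xi^{1/2-s}\,[P_\psi,\rho]\Re B_\xi ,
\]
extended by zero for $t\leq S'-\sigma$. This source is supported in $\{z>z_0\}$, and by \eqref{eq:beam} it satisfies the assumption of Lemma \ref{lem:nonlinear}. Let $w_\xi$ and $v_\xi$ be given by that lemma, and extend them by zero for $t\geq S'$. Since $Y_\xi=0$ for $z\leq z_0$, the function $U+w_\xi$ is an eventually real solution.

On $[S,S']$ we have $U=\psi$. There, the function $ie^{-\ell^2}\xi^{1/2-s}\rho\Re B_\xi$ solves the same equation as $v_\xi$, up to an error which tends to zero by \eqref{eq:beam}. Inequality \eqref{eq:energy} gives
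\[
\sup_{S\leq t\leq S'}\big\|v_\xi-ie^{-\ell^2}\xi^{1/2-s}\rho\Re B_\xi\big\|_s\to0 .
\]
By Lemma \ref{lem:beam} and (iii), it follows that
\[
\limsup_{\xi\to+\infty}\|v_\xi(S)\|_s\leq C_1e^{-\ell^2},\qquad
\liminf_{\xi\to+\infty}\|v_\xi(t^*)\|_{s,\Sigma}\geq C_1^{-1}e^{-\ell^2}K^{s-1/2}\geq3K .
\]
On $[0,S]$, we have $\cP'(U)v_\xi=0$. Since $S\leq3\ell$, inequalities \eqref{eq:energy} and \eqref{eq:choice} give
\[
\limsup_{\xi\to+\infty}\ \sup_{0\leq t\leq S}\|v_\xi(t)\|_s\leq\frac\gamma2 .
\]

By Lemma \ref{lem:nonlinear}, the function $w=w_\xi$ satisfies the two upper bounds when $\xi$ is large, and $\|w(t^*)\|_{s,\Sigma}\geq2K$. Finally, $K=\exp(Te^{-C\sqrt{\log T}})$ and $\ell\leq t^*\leq T$. As $t\mapsto te^{-C\sqrt{\log t}}$ is increasing for large $t$, the lower bound follows.
\end{proof}

\subsection{Convergence}\label{sub:convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
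Set $u_0=\psi$ and $S'_0=0$. For $k\geq1$, we apply Proposition \ref{prop:step} to $U=u_{k-1}$, with $\gamma=2^{-k-1}\eta$ and $t_0=S'_{k-1}+1$. We obtain times $S_k<t_k<S'_k$ and a function $w_k$, and we set $u_k=u_{k-1}+w_k$. The induction can continue, because
\[
\sup_{t\geq0}\|u_k(t)\|_{s-1}\leq\frac\eta2+\sum_{j=1}^k2^{-j-1}\eta\leq\eta .
\]

On a bounded time interval, we have $\|w_k(t)\|_s\leq2^{-k-1}\eta$ for all but finitely many $k$. The series
\[
u:=\psi+\sum_{k\geq1}w_k
\]
therefore converges for the norm $\|\cdot\|_s$, locally uniformly in time, and in particular in $C^2$. The limit vanishes at $z=0$ and satisfies $\cP(u)=0$ for $z\leq z_0$. Hence $\phi=zu$ is a global solution of \eqref{eq:main} of class $\cH^s$, with $\|\phi(0)\|_{\cH^s}\leq\eta$ and $\sup_t\|\phi(t)\|_{\cH^{s-1}}\leq\eta$.

For $t\geq S'_k$, the functions $w_1,\dots,w_k$ vanish, so that
\[
\|u(t)\|_{s-1}\leq\|\psi(t)\|_{s-1}+2^{-k-1}\eta .
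\]
This shows that $\|\phi(t)\|_{\cH^{s-1}}\to0$. At the time $t_k$, the functions $w_j$ with $j<k$ vanish, while $t_k\leq S_j$ for $j>k$. Consequently,
\[
\|\phi(t_k)\|_{\cH^s}\geq\|w_k(t_k)\|_{s,\Sigma}-\eta\geq\exp\Big(t_ke^{-C\sqrt{\log t_k}}\Big).\qedhere
\]
\end{proof}

\section{Appendix: Expansion of the Melnikov function}\label{sec:appendix}

We prove Lemma \ref{lem:melnikov}. The number $b$ is clearly positive. So is $a$, because
\[
\int_0^\infty y^6(2y^2-3)e^{-y^2}\dd y=4\int_0^\infty y^6e^{-y^2}\dd y .
\]

Consider the free ray with label $(t,\varphi,0)$. At time $t+\sigma$, it has position $x(\sigma)$ and angle $\varphi+\widetilde\varphi(\sigma)$, where
\[
x(0)=\widetilde\varphi(0)=0,\qquad\dot x=\operatorname{sgn}(\sigma)\sqrt{1-f/\Omega^2},\qquad\dot{\widetilde\varphi}=f/\Omega .
\]
Along this ray, $zD(z\Psi_\ell)=\delta\Re Z$, with
\[
Z=\sum_{j=0}^2a_jW_j\,e^{i(l_j\widetilde\varphi(\sigma)-\omega_j\sigma)}e^{i(l_j\varphi-\omega_jt)},\qquad
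W_j=i\Big(\frac{l_jf}{\Omega}-\omega_j\Big)z^2\chi R_j+z\,\dot x\,\partial_x(z\chi R_j).
\]
Here $R_j$ stands for $R_j(\sqrt\ell\,x)$. By \eqref{eq:expansion},
\[
\cM(t,\varphi,0)=\delta^2\int\frac{\Omega}{4f}\big(|Z|^2+\Re(Z^2)\big)\dd\sigma .
\]

On each of the two halves $\pm\sigma>0$, we use the variable $y=\sqrt\ell\,x$. By Lemma \ref{lem:modes}, and since $R_j(0)=0$,
\begin{equation}\label{eq:W}
W_j=y^3g_j(y)+\ell^{-1/2}y^2\widetilde g_j(y),
\end{equation}
where $g_j$ and $\widetilde g_j$ are supported in $[0,\sqrt\ell\,x_0)$ and bounded in the Schwartz space of $[0,\infty)$, uniformly in $\ell$. Moreover,
\[
W_j\to-i(1-\Omega^{-1})\,y^2q_{\nu_j}(y)\quad\text{in }L^2(0,\infty).
\]

\paragraph{The term $|Z|^2$.}
Its contribution is a finite sum of exponentials in $(t,\varphi)$, whose frequencies $\omega_j-\omega_k$ and $l_j-l_k$ are bounded. It is therefore enough to find the limits of the coefficients. Since $\sigma$ and $\widetilde\varphi(\sigma)$ are $O(y/\sqrt\ell)$, the phases which depend on $\sigma$ tend to zero. We also have
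\[
|\mathrm{d}\sigma|=\ell^{-1/2}(1-f/\Omega^2)^{-1/2}\dd y,
\]
and $f\to1$ for fixed $y$. Adding the two halves and using the definition of $c_*$, we find that this contribution is
\[
\eps\left(\int_0^\infty y^4\Big|q_0+\alpha q_1e^{-i\theta_1}+\frac14q_0e^{i\theta_2}\Big|^2\dd y+o(1)\right)
\]
in $C^2$. Expanding the square gives the expression of the lemma.

\paragraph{The term $Z^2$.}
Its contribution is also a finite sum of exponentials in $(t,\varphi)$, now with frequencies $O(\ell)$. By \eqref{eq:W}, each coefficient is a sum of terms
\[
\eps\,\ell^{-(6-n)/2}\int_0^\infty y^n\mathsf g(y)\,e^{i\sqrt\ell\,\Xi(y)}\dd y,\qquad n\in\{4,5,6\},
\]
where $\mathsf g$ has the same properties as $g_j$, and
\[
\sqrt\ell\,\Xi=(l_j+l_k)\widetilde\varphi(\sigma)-(\omega_j+\omega_k)\sigma .
\]
The derivative of the right-hand side with respect to $\sigma$ is $2\ell(f/\Omega-1)+O(1)$. By \eqref{eq:x0}, $|\Xi'(y)|$ is bounded below on the support of $\mathsf g$. All the derivatives of $\Xi$ are bounded there.

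We integrate by parts $n+1$ times. The first $n$ boundary terms vanish, so the integral is $O(\ell^{-(n+1)/2})$. Each coefficient is thus $O(\eps\ell^{-7/2})$. Two derivatives in $(t,\varphi)$ cost a factor $O(\ell^2)$, so the contribution of $Z^2$ is $O(\eps\ell^{-3/2})$ in $C^2$. This proves Lemma \ref{lem:melnikov}. \qed

\end{document}
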